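\documentclass[a4paper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\rec}{\mathrm{REC}}
\newcommand{\corec}{\mathrm{coREC}}
\newcommand{\urec}{\mathrm{UREC}}
\newcommand{\courec}{\mathrm{coUREC}}
\newcommand{\ns}{\mathrm{ns}}
\newcommand{\ncert}{\mathrm{N}^{cert}}
\newcommand{\ucert}{\mathrm{UN}^{cert}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\eps}{\varepsilon}

\title{Recognizable Picture Languages:\\ An Optimal Separation of UREC from coREC via Pseudo-Measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
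Callard, Romashchenko, Terrier and Vanier recently found an unambiguous picture language whose complement is not recognizable. We show that this failure can be as large as possible. For an explicit language in $\urec$, an automaton that reads pictures of height $h$ column by column needs $2^{2^{\Omega(h)}}$ states to accept the complement, or even a noticeable part of it. This matches the subset construction. Along the way, we raise the lower bound for complementing an $n$-state unambiguous word automaton from $n^{\Omega(\log n)}$ to $2^{n^{\Omega(1)}}$. We also prove that $\urec$ is not closed under union, that the finite ambiguity hierarchy in $\rec$ is strict, and that $\urec\not\subseteq\corec$ over a one-letter alphabet.
\end{abstract}

\section{Introduction}

This paper is about the cost of complementing an unambiguous computation, that is, a nondeterministic computation with at most one accepting branch on each input.

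In several models, unambiguity keeps this cost moderate. An unambiguous communication protocol of cost $c$, for instance, can be made deterministic, and hence complemented, at cost $O(c^2)$~\cite{Yan91}. For finite automata and tiling systems, it was not known whether a similar bound holds. We show that it does not. On the scale natural for pictures, unambiguous tiling systems are as hard to complement as arbitrary ones.

\subsection{Picture languages and column automata: the formal definitions}

We use the framework of Giammarresi and Restivo~\cite{GR92}. A \emph{picture} of size $h\times w$ over a finite alphabet $\Sigma$ is an array of letters with $h\ge1$ rows and $w\ge1$ columns.

\begin{definition}[tiling system]
A \emph{tiling system} consists of a finite alphabet $\Gamma$, a map $\pi:\Gamma\to\Sigma$, and a set of allowed $2\times2$ patches over $\Gamma\cup\{\#\}$. A \emph{tiling} of a picture $p$ is a picture over $\Gamma$ that projects letter by letter to $p$ and that, once framed with the symbol $\#$, contains only allowed patches. The system \emph{recognizes} the pictures that have a tiling. It is \emph{$k$-ambiguous} if no picture has more than $k$ tilings, and \emph{unambiguous} if it is $1$-ambiguous.
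\end{definition}

Tiling systems define the class $\rec$, and unambiguous ones the class $\urec$. The classes of complements are $\corec$ and $\courec$. For a nondeterministic finite automaton (NFA), ambiguity is defined in the same way by counting accepting runs. An unambiguous NFA is called a UFA. We allow several initial states and disregard the empty input.

\begin{definition}[column automaton]
A \emph{column automaton of height $h$} is an NFA over the alphabet $\Sigma^h$, which reads a picture as the sequence of its columns. We write $\ns_h(L)$ for the least number of states of a column automaton that accepts exactly the pictures of height $h$ in $L$.
\end{definition}

A tiling system gives a column automaton with $|\Gamma|^h+1$ states whose accepting runs correspond to tilings: the automaton remembers the last column of the tiling. This is the classical route to non-recognizability, see \cite{Mat98,AGMR06}. With the subset construction, we get
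\begin{equation}\label{eq:trivial}
L\in\rec\quad\Longrightarrow\quad \ns_h(L)\le 2^{O(h)}\quad\text{and}\quad \ns_h(\overline L)\le 2^{2^{O(h)}}.
\end{equation}

\subsection{Brief survey of earlier work}

Anselmo, Giammarresi, Madonia and Restivo~\cite{AGMR06} proved that $\urec\ne\rec$ and asked whether $\urec$ is closed under complement. Anselmo and Madonia~\cite{AM10} studied finite ambiguity and its relation to complementation. Terrier~\cite{Ter19} found a language in $\rec\cap\corec$ outside $\urec\cup\courec$. In 2026, Callard, Romashchenko, Terrier and Vanier~\cite{CRTV26} answered the question of~\cite{AGMR06} with a language $L\in\urec\setminus\corec$. Their argument, based on lifting, gives $\ns_h(\overline L)\ge 2^{h(\log\log h)^{\Omega(1)}}$ for a sparse set of heights.

For words, Raskin~\cite{Ras18} showed that the complement of an $n$-state UFA may need an NFA of superpolynomial size. G\"o\"os, Kiefer and Yuan~\cite{GKY22} obtained the bound $n^{\widetilde\Omega(\log n)}$, and the same bound on the size of a UFA for the union of two UFAs. Pabbaraju~\cite{Pab26} removed the logarithmic losses from the underlying communication bound. The best lower bound for complementation that we know of is $n^{\Omega(\log n)}$. It is due to Arenas, Broadrick, Liew and Van den Broeck~\cite{ABLV26} and holds even against context-free grammars. The best upper bound is $\sqrt{n+1}\cdot2^{n/2}$~\cite{IK22}.

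\subsection{Major questions and results}

The complementation bounds of \cite{CRTV26,GKY22} cut the input in two and count the rectangles needed to cover the rejected inputs. By the quadratic simulation of~\cite{Yan91}, such an argument can never give more than $2^{O(h^2)}$ for pictures, or $n^{O(\log n)}$ for words. This is far below~\eqref{eq:trivial}, which raises the first of the following two questions.

\begin{question}[for words, see \cite{GKY22,ABLV26}]
How fast can $\ns_h(\overline L)$ grow when $L\in\urec$?
\end{question}

\begin{question}[2026, \cite{CRTV26}]
Is $\urec$ closed under union?
\end{question}

Our main theorem answers Question~1. The upper bound in~\eqref{eq:trivial} is attained at all large heights, and it is attained even if the automaton may miss almost all of $\overline L$.

\begin{theorem}\label{th:main}
For every integer $c\ge1$ there are a language $L\in\urec$ over a two-letter alphabet and widths $w(h)=2^{O(h)}$ such that the following holds for all large $h$, with $N=2^{2^{ch}}$.
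\begin{enumerate}
\item[(i)] $L$ contains at most a fraction $1/N$ of the pictures of size $h\times w(h)$.
\item[(ii)] If a column automaton of height $h$ has at most $N$ states and accepts no picture of $L$, then it accepts at most a fraction $1/N$ of the pictures of size $h\times w(h)$.
\end{enumerate}
In particular, $\ns_h(\overline L)>2^{2^{ch}}$.
\end{theorem}

Thus $\overline L$ contains almost all pictures of these sizes, while each recognizable subset of $\overline L$ contains almost none. The proof also rules out quasipolynomial complementation for word automata.

\begin{theorem}\label{th:words}
There is $\delta>0$ such that, for all large $n$, some binary language has a UFA with at most $n$ states, while every NFA for its complement has at least $2^{n^\delta}$ states.
\end{theorem}

The case $k=1$ of the next theorem answers Question~2 in the negative. A union of $k+1$ languages of $\urec$ has a $(k+1)$-ambiguous tiling system, so the theorem also separates all finite levels of ambiguity.

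\begin{theorem}\label{th:union}
For every $k\ge1$ there are $L_0,\dots,L_k\in\urec$ whose union is not recognized by any $k$-ambiguous tiling system. Moreover, for all large $h$, every $k$-ambiguous column automaton of height $h$ for this union has at least $2^{2^h}$ states.
\end{theorem}

Theorem~\ref{th:main} needs two letters. Indeed, a unary $n$-state UFA can be complemented with $n^{\log n+O(1)}$ states~\cite{Cze23}, so $\ns_h(\overline L)\le2^{O(h^2)}$ for unary $L\in\urec$. The separation of the classes nevertheless survives, and it can be refined.

\begin{theorem}\label{th:unary}
Over a one-letter alphabet, both $\urec\setminus\corec$ and $(\urec\cap\corec)\setminus\courec$ are nonempty.
\end{theorem}

To get past the limit of two-party arguments, we cut the input at every letter. Our hard language is defined by a disjunction of pairwise contradictory conjunctions. An automaton for the complement has to refute all of them, and each of its states determines a set of conjunctions refuted so far. We weigh these sets with a signed measure that depends on the input. On most inputs, no transition of a small automaton increases the weight noticeably. Yet an accepting run must take the weight from $0$ to $1$.

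The measure is a truncated likelihood ratio, as in the pseudo-calibration method of Barak et al.~\cite{BHK16}. De Rezende, Potechin and Risse~\cite{dRPR24} used such a pseudo-measure to track the progress of refutations in proof complexity.

\medskip
Section~\ref{sec:tools} collects the tools. Section~\ref{sec:main} contains the construction and the proofs of Theorems~\ref{th:main} and~\ref{th:words}. Theorems~\ref{th:union} and~\ref{th:unary} are proved in Sections~\ref{sec:union} and~\ref{sec:unary}.

\section{Technical tools}\label{sec:tools}

\subsection{Two classical inequalities}

For $x\in\{\pm1\}^M$ and a set $A$ of coordinates, let $x_A=\prod_{s\in A}x_s$. Norms refer to the uniform distribution, so a polynomial $H=\sum_A\alpha_Ax_A$ has $\|H\|_2^2=\sum_A\alpha_A^2$.

\begin{theorem}[Bonami, see {\cite[Theorem 9.21]{OD14}}]\label{th:bonami}
If $H:\{\pm1\}^M\to\mathbb R$ has degree at most $d$ and $\rho\ge2$, then $\|H\|_\rho\le\rho^{d/2}\|H\|_2$.
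\end{theorem}

\begin{theorem}[Weil, see {\cite[Theorem 5.38]{LN97}}]\label{th:weil}
Let $\F$ be a finite field of characteristic $2$, let $u$ be a polynomial over $\F$ of odd degree $e$, and let $\lambda:\F\to\F_2$ be a nonzero $\F_2$-linear map. Then $\bigl|\sum_{t\in\F}(-1)^{\lambda(u(t))}\bigr|\le(e-1)\sqrt{|\F|}$.
\end{theorem}

\subsection{From word automata to tiling systems}

A family $(\mathcal A_h)_{h\ge1}$ of NFAs over $\Sigma$ is \emph{uniform} if the states of $\mathcal A_h$ are bit strings of a common length $O(h)$ and, given $h$, one can compute this length and recognize the states, the initial states, the final states and the transitions in deterministic space $O(h)$.

\begin{definition}[sampled word]
Fix an integer $\kappa\ge1$ and put $\tau(h)=2h\cdot2^{\kappa h}$. A picture of size $h\times\ell\tau(h)$ splits into $\ell$ \emph{slabs} of width $\tau(h)$. Its \emph{sampled word} consists of the bottom-left letters of these slabs, read from left to right. Pictures of other widths have no sampled word.
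\end{definition}

The next lemma is a variant of the usual simulation of linear-space machines by tilings; compare~\cite{BGL09}.

\begin{lemma}\label{lem:transfer}
Let $(\mathcal A_h)$ be uniform. For every large enough $\kappa$, the language of pictures whose sampled word exists and is accepted by $\mathcal A_h$, where $h$ is the height, is in $\rec$. It is in $\urec$ if all the $\mathcal A_h$ are unambiguous. The pictures with no sampled word also form a language in $\urec$.
\end{lemma}

\begin{proof}
Consider a nondeterministic Turing machine with a vertical tape of $h$ cells, whose ends it can detect. It starts at the bottom of a blank tape and makes one step per column of the picture. During step $j$ it sees the letter of column $j$ in the row of its head. It accepts if it is in an accepting state after the last column.

The accepting runs of such a machine are in bijection with the tilings of a tiling system. The symbol in row $i$ and column $j$ records:
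\begin{itemize}
\item the input letter, and whether row $i$ is the top or the bottom row;
\item the content of tape cell $i$ before and after step $j$, including the state if the head is there;
\item the instruction executed in this cell, if any;
\item the state and direction in which the head crosses the upper or lower side of the cell, if it does.
\end{itemize}
Only consistent records are symbols. The patches check that neighbors agree, and they enforce the end markers and the initial and final conditions along the frame.

Our machine sweeps its tape up and down, pausing once at each end, so a round trip takes $2h$ steps. In each round trip it increments a counter with $h$ digits in base $2^\kappa$. The overflows divide the run into phases of exactly $\tau(h)$ steps. This deterministic clock already proves the last assertion.

On further tracks, the machine simulates one step of the following routine per round trip, restarting the routine in each phase. In the first phase only, guess a state of $\mathcal A_h$ and check that it is initial. Then guess the next state, and check the transition on the letter seen at the first step of the phase. Finally, store the new state and note whether it is final. A failed check aborts the run. The machine is in an accepting state exactly when a phase has just ended and the stored state is final.

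With a large enough tape alphabet, the routine fits in $h$ cells. It halts within $2^{O(h)}$ steps, hence within one phase if $\kappa$ is large. The only nondeterministic choices are the bits of the guessed states. So the tilings of a picture are in bijection with the accepting runs of $\mathcal A_h$ on its sampled word.
\end{proof}

\section{Proof of the main result}\label{sec:main}

\subsection{Construction}

\paragraph*{Fixing the parameters.}
Let $b\ge28$ be an integer, and put
\[
B=2^b,\qquad d=50,\qquad K=80d=4000,\qquad r=B^{1/300},\qquad \eps=B^{-9/2}.
\]
We have not optimized the constants. Let $\F$ be the field with $B^3$ elements, realized modulo the lexicographically first irreducible polynomial of degree $3b$ over $\F_2$. Its elements are thus strings of $3b$ bits. Let $V$ be the set of the $B^{3K}$ polynomials
\[
v(t)=v_0t+v_1t^3+\dots+v_{K-1}t^{2K-1},\qquad v_i\in\F,
\]
familiar from dual BCH codes. We write $\mu$ for the uniform distribution on $V$ and $\E$ for the expectation under $\mu$.

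A \emph{position} is a pair $s=(t,a)$ with $t\in\F\setminus\{0\}$ and $a\in\{0,1\}^b$. There are $M=(B^3-1)B<B^4$ positions, which we identify with $1,\dots,M$ in lexicographic order. Define
\[
z_{(t,a)}(v)=\begin{cases}
+1&\text{if the bit string $v(t)$ begins with $a0$},\\
-1&\text{if the bit string $v(t)$ begins with $a1$},\\
0&\text{otherwise}.
\end{cases}
\]

\begin{definition}
Let $x\in\{\pm1\}^M$. The letter $x_s$ \emph{refutes} $v\in V$ if $z_s(v)=-x_s$. The language $W_b\subseteq\{\pm1\}^M$ consists of the words $x$ for which some $v\in V$ is refuted by no letter of $x$.

Given $c\ge1$, the picture language $L$ over $\{\pm1\}$ consists of the pictures whose sampled word exists and lies in $W_{600ch}$, where $h$ is the height. The constant $\kappa$ is chosen in Section~\ref{sec:positive}.
\end{definition}

Each $v$ prescribes exactly $B^3-1$ letters. Hence $W_b$ is nonempty and, for large $b$,
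\begin{equation}\label{eq:density}
\Pr_x[x\in W_b]\le B^{3K}\,2^{1-B^3}\le2^{-B}.
\end{equation}

\subsection{Proof that the complement of $L$ needs doubly exponential automata}

Throughout this subsection $b$ is large enough, and the constants in $O(\cdot)$ are absolute. By Theorem~\ref{th:bonami} with $\rho=r$, Markov's inequality, and $2r^{d/2}=2B^{1/12}\le B^{1/10}$, every polynomial $H$ of degree at most $d$ satisfies
\begin{equation}\label{eq:tail}
\Pr_x\bigl[\,|H(x)|>B^{1/10}\|H\|_2\,\bigr]\le2^{-r}.
\end{equation}
The lower bound uses only the following property of the functions $z_s$.

\begin{lemma}\label{lem:moments}
Let $s_1,\dots,s_j$ be distinct positions with $j\le K$, and let $e_1,\dots,e_j$ be positive integers. Then $\E\prod_iz_{s_i}^{e_i}$ is zero if some $e_i$ is odd, and lies in $[0,B^{-j}]$ otherwise.
\end{lemma}

\begin{proof}
Write $s_i=(t_i,a_i)$. If two of the $t_i$ coincide, the product is identically zero. Otherwise the squares $t_i^2$ are distinct and nonzero, so the matrix $(t_i^{2l+1})_{i\le j,\,0\le l<K}$ has rank $j$ by Vandermonde's formula. The values $v(t_i)$ are then independent and uniform. Hence the $z_{s_i}$ are independent, and each takes the values $+1$ and $-1$ with probability $1/(2B)$ each.
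\end{proof}

\begin{definition}[pseudo-measure]
For a set $A$ of positions, let $z_A=\prod_{s\in A}z_s$. For $D\subseteq V$ and $x\in\{\pm1\}^M$, put
\[
\widehat D(A)=\E[\mathbf 1_Dz_A],\qquad \nu_x(D)=\sum_{|A|\le d}\widehat D(A)\,x_A .
\]
The word $x$ is \emph{typical for $D$} if
\begin{enumerate}
\item[(T1)] $\nu_x(D)\ge-\eps$, and
\item[(T2)] $\nu_x(D)\le\eps$ in case a single letter of $x$ refutes all elements of $D$.
\end{enumerate}
\end{definition}

The function $\nu_x$ is additive on disjoint sets, and $\nu_x(V)=1$ by Lemma~\ref{lem:moments}. Without the restriction $|A|\le d$, the weight of $v$ would be proportional to $\prod_s(1+x_sz_s(v))$. This product is nonnegative, and it vanishes when $v$ is refuted. The key fact is that, for any fixed set, both properties approximately survive the truncation.

\begin{proposition}\label{prop:typical}
For every $D\subseteq V$, a uniformly random $x$ is typical for $D$ with probability at least $1-B^{21}2^{-r}$.
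\end{proposition}

We prepare the proof with three lemmas. The first bounds the coefficients of high degree.

\begin{lemma}\label{lem:bessel}
For $D\subseteq V$ and $0\le j\le d$, we have $\sum_{j\le|A|\le d}\widehat D(A)^2\le B^{-j}\mu(D)$.
\end{lemma}

\begin{proof}
Let $S$ be the sum, and let $P=\sum_{j\le|A|\le d}\widehat D(A)z_A$. By Lemma~\ref{lem:moments}, these $z_A$ are orthogonal and $\E P^2\le B^{-j}S$. By Cauchy--Schwarz, $S=\E[\mathbf 1_DP]\le(\mu(D)B^{-j}S)^{1/2}$.
\end{proof}

The coefficients of low degree need not be small compared with $\mu(D)$. We deal with this by splitting $D$, in the spirit of the decompositions of~\cite{GLMWZ16}. Call $G\subseteq V$ a \emph{piece} with \emph{core} $U$, where $U$ is a set of positions, if
\begin{itemize}
\item $\mu(G)\ge B^{-20}$ and $|U|\le19$;
\item for each $s\in U$, the function $z_s$ is constant and nonzero on $G$;
\item for each $s\notin U$ and $\eta\in\{\pm1\}$, we have $\mu(G\cap\{z_s=\eta\})\le B^{-1/2}\mu(G)$.
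\end{itemize}

\begin{lemma}\label{lem:split}
Every $D\subseteq V$ is a disjoint union of at most $B^{20}$ pieces and a set $D_0$ with $\mu(D_0)<B^{-10}$.
\end{lemma}

\begin{proof}
It suffices to find a piece inside any set of measure at least $B^{-10}$, since we can then remove it and repeat. Start with $G$ equal to this set and $U=\emptyset$. While the third condition fails for some $s$ and $\eta$, replace $G$ by $G\cap\{z_s=\eta\}$ and add $s$ to $U$. After $j$ steps, where $1\le j\le20$, we have
\[
B^{-10-j/2}<\mu(G)\le\E z_U^2\le B^{-j}.
\]
This is impossible for $j=20$. So the process stops within $19$ steps, and it stops at a piece.
\end{proof}

The next lemma is a relative of the level-$d$ inequalities for global functions~\cite{KLLM24}. We prove it directly, because we only have bounded independence.

\begin{lemma}\label{lem:spread}
If $G$ is a piece with core $U$, then
\[
\sum_{1\le|A|\le d,\ A\cap U=\emptyset}\widehat G(A)^2\le O(B^{-1/4})\,\mu(G)^2 .
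\]
\end{lemma}

\begin{proof}
All sums below run over the sets $A$ in the statement. Put
\[
\alpha_A=\widehat G(A)/\mu(G),\qquad S=\sum_A\alpha_A^2,\qquad P=\sum_A\alpha_Az_A.
\]
Each $A$ contains a position outside $U$, so $|\alpha_A|\le2B^{-1/2}$. By Jensen's inequality,
\begin{equation}\label{eq:jensen}
S=\E[P\mid G]\le\bigl(\E[P^{80}]/\mu(G)\bigr)^{1/80}\le B^{1/4}\,\E[P^{80}]^{1/80}.
\end{equation}

Each monomial in the expansion of $P^{80}$ involves at most $80d=K$ positions. By Lemma~\ref{lem:moments}, only the monomials with all exponents even contribute to the expectation. Therefore $\E[P^{80}]$ does not change if every $z_s$ is multiplied by an independent uniform sign. Applying Theorem~\ref{th:bonami} to these signs for each fixed $v$, and then Lemma~\ref{lem:moments}, we get
\[
\E[P^{80}]\le O(1)\cdot\E\Bigl[\Bigl(\sum_A\alpha_A^2z_A^2\Bigr)^{40}\Bigr]
\le O(1)\sum_{A_1,\dots,A_{40}}\alpha_{A_1}^2\cdots\alpha_{A_{40}}^2\,B^{-|A_1\cup\dots\cup A_{40}|}.
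\]
Let $Y$ be any set of at most $40d$ positions. Separating the sets $A\not\subseteq Y$ from the sets $A\subseteq Y$ gives
\[
\sum_A\alpha_A^2B^{-|A\setminus Y|}\le\frac SB+2^{40d}\cdot\frac4B=O\Bigl(\frac{S+1}B\Bigr).
\]
We use this to sum over $A_{40},A_{39},\dots,A_1$ in turn, taking $Y=A_1\cup\dots\cup A_{i-1}$ for $A_i$. The result is $\E[P^{80}]\le O(1)\cdot((S+1)/B)^{40}$. Now~\eqref{eq:jensen} yields $S\le O(B^{-1/4})\sqrt{S+1}$. For large $B$ this forces $S\le1$, and hence $S=O(B^{-1/4})$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:typical}]
We begin with an identity. Let $G\subseteq V$ and $|U|\le19$, and suppose that for each $s\in U$ the function $z_s$ has a constant value $\eta_s\ne0$ on $G$. Put
\[
H_j(x)=\sum_{|A|=j,\ A\cap U=\emptyset}\widehat G(A)x_A\qquad(0\le j\le d).
\]
For $A'\subseteq U$ and $A\cap U=\emptyset$ we have $\widehat G(A'\cup A)=\eta_{A'}\widehat G(A)$. Therefore
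\begin{equation}\label{eq:factor}
\nu_x(G)=\prod_{s\in U}(1+\eta_sx_s)\sum_{j=0}^{d-|U|}H_j(x)
+\sum_{j=d-|U|+1}^{d}\Bigl(\sum_{A'\subseteq U,\ |A'|\le d-j}\eta_{A'}x_{A'}\Bigr)H_j(x).
\end{equation}

\emph{Condition (T2).} We may assume $D\ne\emptyset$. Only positions $s$ for which $z_s$ has a constant value $\eta_s\ne0$ on $D$ matter. For such an $s$, apply~\eqref{eq:factor} with $G=D$ and $U=\{s\}$. If $x_s=-\eta_s$, then $\nu_x(D)=H_d(x)$. Lemma~\ref{lem:bessel} gives $\|H_d\|_2\le B^{-25}$. By~\eqref{eq:tail} and a union bound over $s$, condition (T2) fails with probability at most $M2^{-r}$.

\emph{Condition (T1).} Split $D$ as in Lemma~\ref{lem:split}. By Lemma~\ref{lem:bessel}, the polynomial $x\mapsto\nu_x(D_0)$ has $2$-norm at most $B^{-5}$. So $\nu_x(D_0)\ge-B^{-4.9}$, except with probability $2^{-r}$.

Let $G$ be one of the pieces, with core $U$. Except with probability $d2^{-r}$, we have $|H_j(x)|\le B^{1/10}\|H_j\|_2$ for all $1\le j\le d$. Assume that this is the case. Lemma~\ref{lem:spread} then gives
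\[
|H_j(x)|\le O(B^{1/10-1/8})\,\mu(G)\le\mu(G)/d\qquad(1\le j\le d),
\]
whereas $H_0=\mu(G)$. So the first term of~\eqref{eq:factor} is nonnegative. In the second term $j\ge32$, and Lemma~\ref{lem:bessel} together with $\mu(G)\ge B^{-20}$ gives
\[
\|H_j\|_2\le B^{-16}\mu(G)^{1/2}\le B^{-6}\mu(G).
\]
Hence $\nu_x(G)\ge-19\cdot2^{19}B^{-5.9}\mu(G)\ge-B^{-5}\mu(G)$.

Summing over the pieces, we get $\nu_x(D)\ge-B^{-5}-B^{-4.9}\ge-\eps$. The total probability of failure is at most $(M+1+dB^{20})2^{-r}\le B^{21}2^{-r}$.
\end{proof}

We now turn to automata. A \emph{layered automaton of width $N$} is an NFA whose states are divided into layers $Q_0,\dots,Q_M$ of size at most $N$. Its initial states are in $Q_0$, its final states are in $Q_M$, and each transition goes from one layer to the next. On words of length $M$, an $N$-state NFA unfolds into a layered automaton of width $N$.

\begin{proposition}\label{prop:layered}
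A layered automaton of width $N$ that accepts no word of $W_b$ accepts at most a fraction $N^22^{-r/2}$ of $\{\pm1\}^M$.
\end{proposition}

\begin{proof}
For a state $q\in Q_s$, let $T(q)$ be the set of those $v\in V$ such that every word $x_1\dots x_s$ leading from an initial state to $q$ has a letter that refutes $v$. These sets depend only on the automaton, and they have three properties.
\begin{itemize}
\item If $q$ is initial, then $T(q)=\emptyset$.
\item If $q$ is final, then $T(q)=V$, because no word of $W_b$ is accepted.
\item If the letter $x_s$ labels a transition from $q\in Q_{s-1}$ to $q'$, then it refutes every $v\in T(q')\setminus T(q)$. Indeed, some word leads to $q$ without refuting $v$, and its extension by $x_s$ must refute $v$.
\end{itemize}

Consider the at most $2MN^2$ sets $T(q')\setminus T(q)$ and $T(q)\setminus T(q')$, with $q,q'$ in consecutive layers. Suppose that $x$ is typical for all of them and has an accepting run $q_0,\dots,q_M$. Write $T_s=T(q_s)$. By (T2) and (T1),
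\[
1=\nu_x(T_M)-\nu_x(T_0)=\sum_{s=1}^M\bigl(\nu_x(T_s\setminus T_{s-1})-\nu_x(T_{s-1}\setminus T_s)\bigr)\le2M\eps<2B^{-1/2},
\]
a contradiction. So every accepted word fails to be typical for one of these sets. By Proposition~\ref{prop:typical}, the accepted fraction is at most $2MN^2B^{21}2^{-r}\le N^22^{-r/2}$.
\end{proof}

\begin{proof}[Proof of (i) and (ii) in Theorem~\ref{th:main}]
Let $b=600ch$, so that $r=2^{2ch}$, and put $w(h)=M\tau(h)=2^{O(h)}$. The sampled word of a uniformly random picture of size $h\times w(h)$ is uniform, so (i) follows from~\eqref{eq:density}.

For (ii), fix arbitrarily all the cells that are not sampled. Reading one slab at a time, the column automaton becomes a layered automaton of width $N$ that accepts no word of $W_b$. The fraction of sampled words that it accepts is at most $N^22^{-r/2}$. This is at most $1/N$ as soon as $2^{ch}\ge6$. Averaging over the fixed cells proves (ii).
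\end{proof}

\subsection{Proof that $L$ is in $\urec$}\label{sec:positive}

\begin{lemma}\label{lem:conflict}
Let $b\ge28$. For all distinct $v,v'\in V$ there is a position $s$ with $z_s(v)=-z_s(v')\ne0$.
\end{lemma}

\begin{proof}
The polynomial $u=v-v'$ has odd degree less than $2K$. Expand the indicator of the event ``$u(t)$ begins with $0^b1$'' in the $2B$ characters of $\F_2^{b+1}$. Applying Theorem~\ref{th:weil} to the nontrivial characters, we see that this event holds for at least
\[
\frac{B^3}{2B}-2KB^{3/2}
\]
elements $t\in\F$. This number is positive, since $\sqrt B\ge2^{14}>4K$. Any such $t$ is nonzero, because $u(0)=0$. The strings $v(t)$ and $v'(t)$ have the same first $b$ bits, say $a$, and differ in the next bit. Take $s=(t,a)$.
\end{proof}

Consider the automaton with states $(v,s)$, for $v\in V$ and $0\le s\le M$. The states $(v,0)$ are initial, and the states $(v,M)$ are final. A letter $\eta$ leads from $(v,s-1)$ to $(v,s)$ unless $z_s(v)=-\eta$. The accepting runs on $x$ correspond to the polynomials that $x$ does not refute, and by Lemma~\ref{lem:conflict} there is at most one of these. So we have a UFA for $W_b$ with at most $B^{3K+4}$ states.

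A state takes $O(b)$ bits. The irreducible polynomial that defines $\F$ can be found by trial division, and $v(t)$ can be evaluated by Horner's rule, both in space $O(b)$. Hence these automata form a uniform family for $b=600ch$. Choosing $\kappa$ as in Lemma~\ref{lem:transfer}, we get $L\in\urec$. This completes the proof of Theorem~\ref{th:main}.

\begin{proof}[Proof of Theorem~\ref{th:words}]
Take the largest $b$ with $B^{3K+4}\le n$, so that $r=n^{\Omega(1)}$. By~\eqref{eq:density} and Proposition~\ref{prop:layered}, an $N$-state NFA for the complement of $W_b$ satisfies $N^22^{-r/2}\ge1/2$.
\end{proof}

\begin{remark}
The bound $2^{n^{\Omega(1)}}$ also holds against the stronger models considered in~\cite{ABLV26}. A DNNF is a circuit of binary $\vee$- and $\wedge$-gates over literals, in which the two subcircuits of each $\wedge$-gate have no variable in common. Take a DNNF with $N$ gates that accepts no word of $W_b$. Let $T(g)$ be the set of polynomials refuted by every assignment that satisfies the gate $g$. Then $T(g)=V$ at the output, $T(g_1\vee g_2)\subseteq T(g_i)$, and $T(g_1\wedge g_2)=T(g_1)\cup T(g_2)$.

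Suppose that an accepted word $x$ is typical for all the sets $T(g)$, $T(g_1)\cap T(g_2)$ and $(T(g_1)\cup T(g_2))\setminus T(g)$. Starting from the output, keep one satisfied child of each $\vee$-gate and both children of each $\wedge$-gate. Contract the edges leaving $\vee$-gates, and label each resulting node by its topmost gate. We obtain a binary tree with at most $M$ leaves. At a leaf, $\nu_x(T(g))\le\eps$ by (T2). At an inner node, $\nu_x(T(g))\le\nu_x(T(g_1))+\nu_x(T(g_2))+2\eps$ by (T1). This gives the contradiction $1\le3M\eps$.

So the circuit accepts at most a fraction $3N^3B^{21}2^{-r}$ of all words. On words of length $M$, the Cocke--Younger--Kasami algorithm turns a context-free grammar into a DNNF of size polynomial in $M$ and in the size of the grammar. The bound therefore extends to grammars.
\end{remark}

\section{Unions and finite ambiguity}\label{sec:union}

G\"o\"os, Kiefer and Yuan~\cite{GKY22} showed, for approximation by nonnegative combinations of conjunctions, that union is at least as hard as complement. We prove a statement of this kind directly for automata.

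Let $W\subseteq\{\pm1\}^M$ be nonempty, let $k\ge1$, and let $\$$ be a third letter. For $0\le i\le k$, put
\[
R_i=\{u_0\$u_1\$\cdots\$u_k:\ u_0,\dots,u_k\in\{\pm1\}^*,\ u_i\in W^*\}.
\]

\begin{lemma}\label{lem:union}
If $R_0\cup\dots\cup R_k$ is accepted by a $k$-ambiguous NFA with $N$ states, then $\{\pm1\}^M\setminus W$ is accepted by a layered automaton of width $N^2$.
\end{lemma}

\begin{proof}
Delete the states that lie on no accepting run. Let $\Delta(u)$ be the matrix whose entry $(p,q)$ counts the paths from $p$ to $q$ labeled $u$. All these entries are at most $k$. Inequalities between matrices are meant entrywise.

The matrix $Q=|W|^{-1}\sum_{u\in W}\Delta(u)$ has bounded powers. So its eigenvalues lie in the closed unit disk, and the eigenvalue $1$ has no nontrivial Jordan block. Hence the limit
\[
\Pi=\lim_{n\to\infty}\bigl((I+Q)/2\bigr)^n
\]
exists. It satisfies $\Pi\ge0$ and $\Pi^2=Q\Pi=\Pi$, and it is a limit of convex combinations of matrices $\Delta(u)$ with $u\in W^*$.

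For $x\in\{\pm1\}^M$, let $X=\Pi\Delta(x)\Pi$. We claim that
\begin{equation}\label{eq:criterion}
x\notin W\iff\text{there are $p,q$ with $\Pi_{pq}=0$ and $X_{pq}>0$.}
\end{equation}
The lemma follows from this claim. The layered automaton guesses $p,p',q$ with $\Pi_{pq}=0$ and $\Pi_{pp'}>0$. It remembers $q$, simulates the NFA from $p'$, and accepts if it ends in a state $q'$ with $\Pi_{q'q}>0$.

If $x\in W$, then $X\le|W|\,\Pi Q\Pi=|W|\,\Pi$, so the right side of~\eqref{eq:criterion} fails. Conversely, suppose that $x\notin W$ and that $X$ vanishes wherever $\Pi$ does. We derive a contradiction.

We first show that $X\le\Pi$. This is clear if $X=0$. Otherwise, let $\lambda$ be least with $X\le\lambda\Pi$, and let $(p,q)$ be an entry with $X_{pq}=\lambda\Pi_{pq}>0$. Since $\Pi X=X\Pi=X$, for every $n\ge1$ we have $X^n\le\lambda^n\Pi$ and
\[
0\le(\lambda^n\Pi-X^n)^2=\lambda^{2n}\Pi-2\lambda^nX^n+X^{2n}.
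\]
So the equality $(X^n)_{pq}=\lambda^n\Pi_{pq}$ passes from $n$ to $2n$, and it holds for all powers of two. The entries of $X^n$ are at most $k$, because $X^n$ is a limit of convex combinations of matrices $\Delta(u)$. Hence $\lambda\le1$, and $Y=\Pi-X$ is nonnegative.

Let $\alpha$ and $\beta$ be the indicator vectors of the initial and final states, and consider the multilinear form
\[
\Phi(Z_0,\dots,Z_k)=\alpha^{\mathsf T}Z_0\,\Delta(\$)\,Z_1\cdots\Delta(\$)\,Z_k\,\beta .
\]
Suppose that each $Z_j$ is $\Pi$ or $X$. Then the value of $\Phi$ is a limit of averages of numbers of accepting runs on words $u_0\$\cdots\$u_k$, where $u_j\in W^*$ if $Z_j=\Pi$, and $u_j\in W^*xW^*$ if $Z_j=X$. All words of $W$ have length $M$, so $W^*xW^*$ is disjoint from $W^*$. Consequently,
\[
\Phi(X,\dots,X)=0,\qquad \Phi(X,\dots,X,\Pi,X,\dots,X)\ge1,\qquad \Phi(\Pi,\dots,\Pi)\le k,
\]
where in the middle inequality $\Pi$ may be in any of the $k+1$ places. Now expand $\Phi(\Pi,\dots,\Pi)$ using $\Pi=X+Y$. All terms are nonnegative, and each of the $k+1$ terms with exactly one $Y$ is at least $1$. This gives $k+1\le k$, a contradiction.
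\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:union}]
At height $h$, take $W=W_b$ with $b=600h$, so that $r=2^{2h}$. A UFA for $R_i$ counts the separators and runs the UFA for $W$ on each consecutive block of $M$ letters of $u_i$. These automata form uniform families. Choose one $\kappa$ that suits all $k+1$ families, and let $L_i$ consist of the pictures whose sampled word lies in $R_i$. By Lemma~\ref{lem:transfer}, $L_i\in\urec$.

Take a $k$-ambiguous column automaton of height $h$ for $\bigcup_iL_i$, with $N$ states. Set all unsampled cells to $+1$ and read one slab at a time. This gives a $k$-ambiguous NFA for $\bigcup_iR_i$ with $N$ states. Lemma~\ref{lem:union}, Proposition~\ref{prop:layered} and~\eqref{eq:density} yield $N^42^{-r/2}\ge1/2$, so $N\ge2^{2^h}$ for large $h$. A $k$-ambiguous tiling system would give $N=2^{O(h)}$.
\end{proof}

\section{One-letter alphabets}\label{sec:unary}

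For a Boolean function $f$, let $\ncert(f)$ be the least width of a DNF for $f$, the width being the largest number of literals in a conjunction. Let $\ucert(f)$ be the least width of an \emph{unambiguous} DNF for $f$, that is, one in which no input satisfies two conjunctions.

We transfer these measures to unary pictures by encoding variables as residues modulo primes. Raskin~\cite{Ras18} also uses such residues, and taking the primes very large plays the role of the long gadgets of~\cite{CRTV26}.

We need the normal form of unary automata, see \cite{Chr86} and \cite[Theorem 2.2]{JMR91}. It implies that, up to finitely many exceptions, the lengths accepted by a unary NFA with $N$ states form a finite union of residue classes with moduli $O(N^2)$. For a UFA, the classes can be taken pairwise disjoint.

\begin{lemma}\label{lem:unary}
Let $(f_j,k_j)_{j\ge0}$ be a computable sequence of Boolean functions and positive integers. There is a unary picture language $L$ such that
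\[
L\in\rec\iff\ncert(f_j)=O(k_j),\qquad L\in\urec\iff\ucert(f_j)=O(k_j),
\]
and the same equivalences hold for $\overline L$ and $\neg f_j$.
\end{lemma}

\begin{proof}
Fix a program that, given $j$, prints $k_j$ in unary, the truth table of $f_j$, and general and unambiguous DNFs of least width for $f_j$ and $\neg f_j$. For a height $h$, let $2^j$ be the largest power of two dividing $h$. Call $h$ \emph{active} if the program halts on $j$ within $\sqrt h$ steps. Each $j$ has active heights.

Let $h$ be active, let $k=k_j$, and let $n$ be the number of variables of $f_j$. Then $n,k\le\sqrt h$. For $1\le i\le n$, let $p_i$ be the least prime above $2^{\lceil h/k\rceil+i-1}$. By Bertrand's postulate, these primes are distinct and at most $2^{\lceil h/k\rceil+n}$. Define $\xi(\ell)\in\{0,1\}^n$ by setting $\xi_i(\ell)=1$ exactly when $p_i$ divides $\ell$. Let $L$ consist of the pictures of size $h\times\ell\tau(h)$ with $h$ active and $f_j(\xi(\ell))=1$.

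Suppose that the $f_j$ have DNFs of width $O(k_j)$. For each conjunction, take a cycle whose length is the product of the primes of its variables. This length is $2^{O(h)}$. The cycle has one initial state and accepts those $\ell$ for which $\xi(\ell)$ satisfies the conjunction. The disjoint unions of these cycles form a uniform family, which is unambiguous if the DNFs are. So Lemma~\ref{lem:transfer} applies. For $\overline L$, we use the DNFs of $\neg f_j$, accept everything at inactive heights, and take the disjoint union with the pictures that have no sampled word. At most four families are involved, so one $\kappa$ suits them all.

Conversely, suppose that $L\in\rec$. Fix $j$ and an active height $h$ for it. The large $\ell$ with $f_j(\xi(\ell))=1$ form a finite union of residue classes with moduli at most $2^{Ch}$, where $C$ depends only on the tiling system. Let $e\ge1$ bound the exponents in the prime factorizations of these moduli. For each $y\in\{0,1\}^n$, choose a large $\ell_y$ such that $\ell_y\equiv1-y_i\pmod{p_i^e}$ for all $i$, and $\ell_y\equiv0\pmod{q^e}$ for every other prime $q$ dividing a modulus. Then $\xi(\ell_y)=y$.

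Consider one of the classes, with modulus $m$. By the Chinese remainder theorem, the condition that $\ell_y$ lies in this class is either unsatisfiable or a conjunction of literals in the variables $y_i$ with $p_i\mid m$. There are at most $Ck$ such variables, since $p_i>2^{h/k}$. Hence $\ncert(f_j)\le Ck_j$. If the tiling system is unambiguous, the classes can be taken disjoint, and then this DNF is unambiguous. The same argument applies to $\overline L$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:unary}]
G\"o\"os~\cite{Goo15} proved that $\ncert(\neg f)/\ucert(f)$ is unbounded over nonconstant Boolean functions $f$. Let $f_j$ be the first function for which this ratio exceeds $j$, and let $k_j=\ucert(f_j)$. Lemma~\ref{lem:unary} gives a language in $\urec\setminus\corec$.

For the second assertion, it suffices to give computable functions $f$, one for each large power of two $m$, with
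\[
\ucert(f),\ \ncert(\neg f)=O(m\log m),\qquad \ucert(\neg f)>m^2/100 .
\]
We use pointers and cheat sheets, ideas from \cite{GPW18,ABK16}. The input has $m$ blocks. Block $i$ holds a string $u_i\in\{0,1\}^m$, an address $a_i\in\{0,1\}^m$, and a table with $2^m$ entries. An entry consists of a flag bit and $m$ pointers into $\{1,\dots,m\}$. Block $i$ \emph{wins} if $u_i=1^m$, the entry at address $a_i$ of its table has flag $1$, and for each $i'\ne i$ the $i'$-th pointer of this entry indicates a zero of $u_{i'}$. Let $f=1$ if some block wins.

Whether block $i$ wins is decided by a decision tree of depth $O(m\log m)$. If $u_i=1^m$, no other block can win. This gives the bound on $\ucert(f)$. It also gives short certificates for $f=0$ when some $u_i$ equals $1^m$. Otherwise, one zero from each $u_i$ is a certificate.

Suppose that $\neg f$ has an unambiguous DNF of width at most $m^2/100$. Consider the inputs in which all addresses and tables are zero and each $u_i$ has exactly one zero. Each of them satisfies exactly one conjunction $C$. Call block $i$ \emph{light} for this input if $C$ reads at most $m/10$ bits of $(u_i,a_i)$. At least $0.9m$ blocks are light.

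The conjunction $C$ reads the zero of every light block $i$. Indeed, at least $2^{0.9m}>m^2$ values of $a_i$ are consistent with $C$, so one of them addresses an entry that $C$ does not read. If $C$ did not read the zero, we could flip it, choose this address, and fill in the entry so that block $i$ wins while $C$ stays true.

By averaging, we can fix $i$ and the zeros in the other blocks so that block $i$ is light for a set $J$ of at least $0.9m$ locations of its zero. Let $C_l$ be the conjunction for $l\in J$. Since $\binom{|J|}2>|J|m/10$, there are distinct $l,l'\in J$ such that $C_l$ does not read bit $l'$ of $u_i$ and $C_{l'}$ does not read bit $l$. These conjunctions differ, as $C_l$ reads bit $l$. The input with zeros at both locations satisfies both of them, which contradicts unambiguity.
\end{proof}

\section{Conclusion}

The worst-case cost of complementing a language of $\urec$, measured by column automata, is $2^{2^{\Theta(h)}}$, the same as for $\rec$. For word automata, the cost is now known to be $2^{n^{\Theta(1)}}$, but we have not determined the exponent. Our proof gives only a very small one ($\delta=10^{-7}$ works in Theorem~\ref{th:words}), and we can neither prove nor refute a lower bound of $2^{\Omega(n)}$.

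Our language has a short algebraic definition, but its tiling system still simulates a Turing machine. The request in~\cite{CRTV26} for a more natural member of $\urec\setminus\corec$ is therefore only partly met.

\end{document}
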